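\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\def\M{\mathcal M}
\def\D{\mathbb D}
\def\d{\partial}
\def\db{\overline\partial}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\pair}[1]{\left\langle #1\right\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title[Time-Dependent Potentials on an Arbitrary Manifold]{Recovery of Time-Dependent Electromagnetic Potentials in the Schr\"odinger Equation on an Arbitrary Compact Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

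\begin{document}

\begin{abstract}
We prove that the Dirichlet-to-Neumann map of the dynamical Schr\"odinger equation, measured on any open piece of the boundary for any length of time, determines a compact Riemannian manifold and its time-dependent electromagnetic potentials, up to isometry and gauge. No geometric condition is imposed. The potentials are of Gevrey class $2$ in time and may be rough in space. On simple manifolds, where finite smoothness suffices, we also sharpen the stability theorems of Kian and Tetlow. We drop their boundary matching and divergence conditions and obtain a H\"older exponent $1-O(1/k)$ for potentials with $k$ derivatives. The order $1/k$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the Problem}
Throughout, $(\M,g)$ is a smooth, compact, connected Riemannian manifold of dimension $n\geq2$ with boundary, $\Gamma\subset\d\M$ is open and nonempty, and $T>0$. The potentials are a real $1$-form $A(t,\cdot)$ and a real function $q(t,\cdot)$ on $\M$. With $\Delta_{g,A}=-(d+iA)^*(d+iA)$, let $u^f$ solve
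\begin{equation}\label{ibvp}
\begin{aligned}
i\d_tu+\Delta_{g,A(t)}u+qu&=0&&\text{in }(0,T)\times\M,\\
u&=f&&\text{on }(0,T)\times\d\M,\\
u(0,\cdot)&=0&&\text{in }\M.
\end{aligned}
\end{equation}
If $\nu$ is the outer unit normal, the Dirichlet-to-Neumann (D-to-N) map on $\Gamma$ is
\[
\Lambda^\Gamma f=(\d_\nu+iA\nu)u^f\big|_{(0,T)\times\Gamma},\qquad f\in C_0^\infty((0,T)\times\Gamma).
\]

Consider two systems $(\M_j,g_j,A_j,q_j)$, $j=1,2$, whose boundaries share the open piece $\Gamma$, identified by a diffeomorphism. We say that they are \emph{gauge equivalent} if there are an isometry $\Psi:\M_1\to\M_2$ fixing $\Gamma$ pointwise and a function $m\in W^{1,\infty}((0,T)\times\M_1)\cap L^\infty(0,T;W^{2,\infty}(\M_1))$, equal to $1$ on $(0,T)\times\Gamma$, such that
\begin{equation}\label{gauge}
\abs m=1,\qquad dm=i(\Psi^*A_2-A_1)m,\qquad \d_tm=i(q_1-\Psi^*q_2)m.
\end{equation}
In this case $u_1^f=m\,\Psi^*u_2^f$, so the D-to-N maps agree. If the two manifolds and metrics are the same, then $\Psi$ is the identity. Writing $m=e^{i\phi}$ locally, \eqref{gauge} then becomes $A_2=A_1+d\phi$, $q_2=q_1-\d_t\phi$. We ask whether $\Lambda^\Gamma$ determines the system up to this equivalence, and how stably.

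\subsection{History of the Problem}
For time-independent coefficients, uniqueness on general manifolds follows from the boundary control method of Belishev and Belishev--Kurylev \cite{Be,BK} and from Tataru's unique continuation theorem \cite{Ta}; see \cite{KKLM} for the Schr\"odinger equation. H\"older stability is known on simple manifolds \cite{BDSF,Bel} and on a class of manifolds with trapping \cite{AG}. Uniqueness on arbitrary manifolds of dimension at least three has recently been announced for the elliptic Calder\'on problem \cite{CJLT,OA}. Those works concern stationary equations and are not used here.

For time-dependent potentials in Euclidean domains, Eskin \cite{E2} proved uniqueness, Ben A\"icha \cite{BA} a stability estimate of logarithmic type, and Kian and Soccorsi \cite{KS} H\"older stability. Kian and Tetlow \cite{KT} obtained uniqueness and H\"older stability on simple manifolds, for potentials that agree to high order on the boundary. Their proof gives the exponent $5/528$ for the magnetic potential. Tetlow \cite{Te} proved uniqueness, also for Hermitian connections, on simple surfaces and on manifolds of dimension at least three that have strictly convex boundary and carry a strictly convex function. In \cite{KT,Te} the metric is known, the whole boundary is measured, and the geometric hypothesis serves to invert a ray transform.

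Two further works are close to ours in spirit. Eskin \cite{E1} extended the boundary control method to wave equations whose lower order terms are analytic in time. Filippas, Laurent and L\'eautaud \cite{FLL} proved unique continuation for Schr\"odinger operators whose lower order terms are Gevrey $2$ in time.

\subsection{Main Results}
We say that $(A,q)$ is \emph{Gevrey $2$ in time} if it belongs to $C^\infty([0,T];W^{1,\infty}\times L^\infty)$ and there are $C,R\geq1$ with
\begin{equation}\label{gev}
\norm{\d_t^kA(t)}_{W^{1,\infty}(\M)}+\norm{\d_t^kq(t)}_{L^\infty(\M)}\leq CR^k(k!)^2,\qquad k\geq0,\ t\in[0,T].
\end{equation}
This class is not quasianalytic. It contains potentials of compact support in time, and its smooth members are dense among all smooth potentials. We write $d\sigma_g$ for the surface measure.

\begin{theorem}\label{T1}
(Uniqueness): For $j=1,2$, let $(\M_j,g_j)$ be arbitrary manifolds as above, sharing the boundary piece $\Gamma$, and let $(A_j,q_j)$ be Gevrey $2$ in time. The following are equivalent.
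\begin{enumerate}
\item[(i)] $(\Lambda_1^\Gamma f)\,d\sigma_{g_1}=(\Lambda_2^\Gamma f)\,d\sigma_{g_2}$ for all $f\in C_0^\infty((0,T)\times\Gamma)$.
\item[(ii)] $\norm{u_1^f(T)}_{L^2(\M_1)}=\norm{u_2^f(T)}_{L^2(\M_2)}$ for all $f\in C_0^\infty((0,T)\times\Gamma)$.
\item[(iii)] The two systems are gauge equivalent.
\end{enumerate}
\end{theorem}

Conjugate points, trapped geodesics, nonconvex boundaries and any topology are allowed. The manifold is itself one of the unknowns, and $\Gamma$ and $T$ may be arbitrarily small. We know of no earlier uniqueness theorem for this problem that allows time-dependent potentials on a general manifold.

For stability we take a fixed manifold and $\Gamma=\d\M$, and write $\Lambda_{A,q}$ for the D-to-N map. As in \cite{KT}, it is measured in the operator norm from $H_0^{9/4,3/2}$ to $L^2$; see Section \ref{s2} for notation.

\begin{theorem}\label{T2}
(Almost Lipschitz Stability): There is $c_n>0$, depending only on $n$, with the following property. Let $(\M,g)$ be simple, let $k\geq5$ be an integer, and suppose that
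\begin{equation}\label{apriori}
\norm{A_j}_{W^{k+1,\infty}((0,T)\times\M)}+\norm{q_j}_{W^{k,\infty}((0,T)\times\M)}\leq K,\qquad j=1,2.
\end{equation}
Let $A_1-A_2=A^{sol}+d\phi$ be the Hodge decomposition. Then
\begin{equation}\label{stab}
\norm{A^{sol}}_{L^\infty}+\norm{q_1-q_2+\d_t\phi}_{L^\infty}\leq C\norm{\Lambda_{A_1,q_1}-\Lambda_{A_2,q_2}}^{\frac{k}{k+c_n}},
\end{equation}
where $C$ depends only on $\M,g,T,k,K$. The estimate fails for every exponent greater than $k/(k+\frac1{12})$, even with $L^2$ norms on the left.
\end{theorem}

The case $k=5$ contains Theorems 2 and 3 of \cite{KT}, without their matching conditions on $\d\M$ and without the condition $\delta A_1=\delta A_2$. Every exponent below $1$ is reached for large $k$, and the exponent $1$ is reached for no $k$.

We do not prove Theorem \ref{T1} for potentials that are merely smooth in time, and we give no stability estimate on general manifolds. Our proof goes through unique continuation, which fails locally for some smooth complex potentials \cite{LZ}. Whether unique continuation holds beyond the Gevrey index $2$ is a question raised in \cite{FLL}.

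The proof of Theorem \ref{T1} follows the scheme of the boundary control method. That method needs finite speed of propagation, which \eqref{ibvp} lacks, and the time dependence prevents the usual spectral reduction to a wave equation. Our substitute is to continue a solution to complex times near $t_0$, where it solves a heat equation. Its exponential decay rate at a point then gives the distance from that point to the support of $u(t_0)$. This is a version of Varadhan's formula \cite{Va} for data without a sign, and it is the main new ingredient.

Section \ref{s2} fixes notation. The continuation to complex time is built in Section \ref{s3}, and the decay formula is proved in Section \ref{s4}. Theorem \ref{T1} is proved in Section \ref{s5} and Theorem \ref{T2} in Section \ref{s6}.

\section{Notations}\label{s2}
We write $\M^\circ$ for the interior of $\M$, $d(\cdot,\cdot)$ for the distance and $B(x,r)$ for open balls. On $\M^\circ$, this distance is also the infimum of the lengths of curves in $\M^\circ$. The $L^2$ product $(\cdot,\cdot)$ is linear in its first argument, and $\pair{\cdot,\cdot}_g$ is extended bilinearly. The divergence of a $1$-form is denoted by $\delta$. In the Hodge decomposition $A=A^{sol}+d\phi$ one has $\delta A^{sol}=0$ and $\phi|_{\d\M}=0$. The manifold is \emph{simple} if its boundary is strictly convex and every exponential map is a diffeomorphism from its domain onto $\M$. Put
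\[
H(t)=-\Delta_{g,A(t)}-q(t)=-\Delta_g+L(t),\qquad Lu=-2i\pair{A,du}_g+(\abs A_g^2-i\delta A-q)u.
\]

All our potentials lie in $C^2([0,T];W^{1,\infty}\times L^\infty)$. Hence $H(t)$ is self-adjoint on the fixed domain $\mathcal D=H^2(\M)\cap H^1_0(\M)$ and generates a unitary propagator $U(t,s)$ preserving $\mathcal D$ \cite{Ka}. We call $u(t)=U(t,T)\varphi$, $\varphi\in L^2(\M)$, a \emph{Dirichlet solution}. It is \emph{strong} if $\varphi\in\mathcal D$. Strong solutions, and the solutions $u^f$ with $f\in C_0^\infty$, belong to $C([0,T];H^2)\cap C^1([0,T];L^2)$.

For two solutions of $i\d_tu=Hu$ in this class, Green's formula gives
\[
\frac{d}{dt}(u,v)=i\int_{\d\M}\Big(\overline v\,(\d_\nu+iA\nu)u-u\,\overline{(\d_\nu+iA\nu)v}\Big)d\sigma_g.
\]
In particular,
\begin{equation}\label{flux}
\norm{u^f(T)}_{L^2}^2=-2\im\int_0^T\!\!\int_\Gamma(\Lambda^\Gamma f)\overline f\,d\sigma_g\,dt.
\end{equation}
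For a Dirichlet solution $u$ we define a distribution $\mathcal Nu$ on $(0,T)\times\Gamma$ by
\begin{equation}\label{N}
\langle\mathcal Nu,\overline f\rangle=-i\big(u(T),u^f(T)\big).
\end{equation}
It depends continuously on $u(T)\in L^2$. By Green's formula it equals $\d_\nu u\,d\sigma_g$ when $u$ is strong.

Let $H^{r,s}=H^r(0,T;L^2)\cap L^2(0,T;H^s)$. The space $H_0^{9/4,3/2}$ consists of the $f\in H^{9/4,3/2}((0,T)\times\d\M)$ with $f=\d_tf=0$ at $t=0$. If $(i\d_t-H)v=F$, with zero Dirichlet data and zero initial or final data, then
\begin{equation}\label{fwd}
\norm v_{L^2}\leq C\norm F_{L^2},\qquad\norm v_{H^{1,2}}\leq C\norm F_{H^1(0,T;L^2)}.
\end{equation}
Moreover, $\norm{u^f}_{H^{1,2}}\leq C\norm f_{H^{9/4,3/2}}$ for $f\in H_0^{9/4,3/2}$. The constants are uniform on bounded sets of potentials; see \cite[Section 2]{KS}.

\section{Solutions in Complex Time}\label{s3}
In Sections \ref{s3}--\ref{s5} we assume \eqref{gev} and set
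\[
\beta=\frac1{8eR},\qquad r_0=2\sqrt\beta.
\]
We use the variable $z=y+it$ in $\Pi=\{0\leq y<1,\ 0<t<T\}$, so that $\db=\frac12(\d_y+i\d_t)$. Physical time is the line $y=0$. The first lemma is the standard almost analytic extension; compare \cite{Dy,FLL}.

\begin{lemma}\label{Lext}
Let $c$ be a smooth function on $[0,T]$ with values in a Banach space, with $\norm{c^{(k)}}\leq CR^k(k!)^2$. There is $\tilde c\in C^1(\Pi)$, bounded together with its first derivatives, such that $\tilde c(it)=c(t)$ and $\norm{\db\tilde c}\leq C'e^{-2\beta/y}$.
\end{lemma}

\begin{proof}
Take $\chi\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and put
\[
\tilde c(y+it)=\sum_{k\geq0}\frac{(-iy)^k}{k!}c^{(k)}(t)\chi(eRky).
\]
On the support of the $k$th term we have $Rky\leq1/e$. So this term and its first derivatives are $O((1+k)^2e^{-k})$. After applying $\d_y+i\d_t$, the terms with $k\leq l=\lfloor1/(2eRy)\rfloor$ telescope to $i(-iy)^lc^{(l+1)}(t)/l!$. Hence $\norm{\db\tilde c}\leq C(1+l)^2e^{-l}\leq C'e^{-2\beta/y}$.
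\end{proof}

By Leibniz' rule, the coefficients of $L(t)$ satisfy the hypothesis of Lemma \ref{Lext} in $L^\infty(\M)$. Extending them gives a first order operator $\tilde L(z)$ with bounded coefficients. Given a Dirichlet solution $u$, we define $\tilde u$ by solving, for each fixed $t$, the heat equation
\begin{equation}\label{heat}
(\d_y-\Delta_g+\tilde L)\tilde u=0,\qquad\tilde u|_{\d\M}=0,\qquad\tilde u(it)=u(t).
\end{equation}

\begin{lemma}\label{Lsol}
The function $\tilde u$ is continuous on $\Pi$ with values in $L^2(\M)$. For $y>0$ it is continuous with values in $H^{7/4}(\M)$, and $\nabla_z\tilde u$ and $\nabla_x^2\tilde u$ are locally square integrable in $z$ with values in $L^2(\M)$. For $0\leq s\leq7/4$,
\begin{equation}\label{bounds}
\norm{\tilde u(z)}_{H^s}\leq Cy^{-s/2}\norm{u(T)}_{L^2},\qquad\norm{\db\tilde u(z)}_{H^{7/4}}\leq Ce^{-\beta/y}\norm{u(T)}_{L^2}.
\end{equation}
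Finally, in the sense of distributions on $\{\abs y<1,\ 0<t<T\}\times\Gamma$,
\begin{equation}\label{jump}
\db\big(1_{y>0}\,\d_\nu\tilde u\,d\sigma_g\big)=\tfrac12\,\delta_{y=0}\otimes\mathcal Nu+1_{y>0}\,\d_\nu\db\tilde u\,d\sigma_g.
\end{equation}
\end{lemma}

\begin{proof}
The Dirichlet heat semigroup maps $L^2$ to $H^s$ with norm $O(y^{-s/2})$. By Duhamel's formula and the singular Gronwall inequality, a solution of $(\d_y-\Delta_g+\tilde L)v=F$ with zero boundary values satisfies
\begin{equation}\label{smoothing}
\norm{v(y)}_{H^s}\leq Cy^{-s/2}\Big(\norm{v(0)}_{L^2}+\sup_{0<y'<y}\sqrt{y'}\,\norm{F(y')}_{L^2}\Big),\qquad0\leq s\leq7/4.
\end{equation}
This gives the first bound in \eqref{bounds}, and Duhamel's formula also gives the continuity statements.

Suppose that $u$ is strong. Then $u(t)\in\mathcal D$, $u\in C^1([0,T];L^2)$, and $\tilde L$ is $C^1$ in $z$, so we may differentiate \eqref{heat} in $y$ and in $t$. We obtain
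\[
(\d_y-\Delta_g+\tilde L)\db\tilde u=-(\db\tilde L)\tilde u,\qquad2\db\tilde u|_{y=0}=-Hu+i\d_tu=0,
\]
with zero boundary values. The second bound in \eqref{bounds} follows from \eqref{smoothing}, Lemma \ref{Lext} and the first bound with $s=1$. Also, $\tilde u$ is now continuous up to $y=0$ with values in $H^{7/4}$, so \eqref{jump} is an integration by parts.

Both statements pass to all Dirichlet solutions by density. For \eqref{jump} we use that $\d_\nu:H^{7/4}(\M)\to L^2(\d\M)$ is bounded and that $y^{-7/8}$ is integrable. Maximal $L^2$ regularity for the heat equation controls $\d_y\tilde u$ and $\nabla_x^2\tilde u$ for $y>0$, and $i\d_t\tilde u=2\db\tilde u-\d_y\tilde u$.
\end{proof}

We now fix $t_0\in(0,T)$ and translate $z$ so that the point $it_0$ becomes the origin.

\begin{definition}
A Hilbert space valued function $F$ on a half-disc $\{y>0,\ \abs z<\eps_0\}$ is \emph{admissible} if it is continuous, $\norm F\leq C/y$ and $\norm{\db F}\leq Ce^{-\beta/y}$. Its \emph{rate} is
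\[
\rate F=\min\Big(\beta,\ \liminf_{y\to0^+}\big(-y\log\norm{F(y)}\big)\Big)\in[0,\beta].
\]
If $F$ takes values in $L^2(X)$, its \emph{local rate} at $x\in X$ is the supremum of $\rate(F|_O)$ over the neighbourhoods $O$ of $x$.
\end{definition}

The local rate is lower semicontinuous in $x$. Let $\D=\{\re(1/z)>2/\eps_0\}$, a disc tangent to the line $y=0$ at the origin.

\begin{lemma}\label{Lcomplex}
Let $F$ be admissible.
\begin{enumerate}
\item[(a)] If $1_{y>0}F$ is integrable and $\db(1_{y>0}F)=1_{y>0}\db F$ near $0$, then $\rate F=\beta$.
\item[(b)] For every real $\kappa<\rate F$ we have $\norm{F(z)}\leq C\abs z^{-2}\abs{e^{-\kappa/z}}$ on $\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $G=1_{y>0}F$ is continuous near $0$, because $\db G$ is bounded. Let $\chi$ be a cutoff of small support, equal to $1$ near $0$. Then $\mu=\db(\chi G)$ is supported in $\re w\geq0$, satisfies $\norm{\mu(w)}\leq Ce^{-\beta/\abs w}$, and
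\[
\chi G(z)=\frac1\pi\int\frac{\mu(w)}{z-w}\,d^2w.
\]
The left side vanishes for $\re z<0$. Differentiating there and letting $z\to0$ along the negative axis, we get $\int\mu(w)w^{-l}d^2w=0$ for all $l\geq1$. We may therefore insert the factor $(z/w)^k$ in the integral without changing its value. Since $\sup_{\rho>0}\rho^{-k}e^{-\beta/\rho}=(k/e\beta)^k$, it follows that $\norm{G(y)}\leq C(ky/e\beta)^k$ for small $y$, with $C$ independent of $k$. The choice $k=\lfloor\beta/y\rfloor$ gives $\norm{G(y)}\leq C'e^{-\beta/y}$.

(b) On $\D$ we have $y\geq c\abs z^2$, so $z^2F$ is bounded. This settles the case $\kappa\leq0$. For $\kappa>0$, the function $F_1=z^2e^{\kappa/z}F$ is bounded on $\d\D\setminus\{0\}$ and on the real diameter, and is $O(e^{\kappa/\abs z})$ on $\D$. Moreover $\db F_1$ is bounded on $\D$. Subtracting the Cauchy transform of $1_\D\db F_1$, which is bounded, we get a holomorphic function with the same three bounds. In the variable $1/z$ the two halves of $\D$ are quadrants, so the Phragm\'en--Lindel\"of principle shows that this function is bounded. Hence so is $F_1$.
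\end{proof}

\section{Decay Rates and the Support of a Solution}\label{s4}
Let $u$ be a Dirichlet solution and $t_0\in(0,T)$. By Lemma \ref{Lsol}, $\tilde u$ and $\d_\nu\tilde u$ are admissible, with values in $L^2(\M)$ and $L^2(\d\M)$. Let $\kappa_u(t_0,x)$ be the local rate of $\tilde u$ at $x$ if $x\in\M^\circ$, and that of $\d_\nu\tilde u$ at $x$ if $x\in\d\M$.

\begin{proposition}\label{P}
For every $x\in\M$,
\begin{equation}\label{formula}
2\sqrt{\kappa_u(t_0,x)}=\min\big(r_0,\ d(x,\supp u(t_0))\big).
\end{equation}
\end{proposition}

The inequality $\geq$ is a Gaussian bound. The inequality $\leq$ says that cancellation cannot speed up the decay, and it plays the part of Tataru's theorem \cite{Ta}. It rests on a Carleman estimate for the pair formed by the heat operator and $\db$.

\begin{lemma}\label{Lcarl}
Let $\psi$ be real and smooth near an interior point $x_0$ of a Riemannian manifold, with $\abs{\nabla\psi(x_0)}_g^2>\psi(x_0)$. There are $\alpha,\eps,h_0,C>0$ with the following property. Write $w=a+ib$ and
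\[
E=\exp\Big(\frac{\psi(x)}{hw}-\frac{\alpha\abs{w-1}^2}h\Big).
\]
If $0<h<h_0$, if $F$ has compact support in $\{\abs{w-1}<\eps\}\times B(x_0,\eps)$, and if $F,\nabla_wF,\nabla_x^2F\in L^2$, then
\begin{equation}\label{carl}
h^{1/2}\big(\norm{EF}+\norm{Eh\nabla_xF}\big)\leq C\big(\norm{E(h\d_a-h^2\Delta_g)F}+\norm{Eh\d_{\bar w}F}\big).
\end{equation}
The norms are those of $L^2(da\,db\,dV_g)$.
\end{lemma}

\begin{proof}
We may take $F$ smooth. Constants below are independent of the small parameters $\alpha,\eps,h$. Put $G=EF$, let $\mathcal R$ be the sum of the two norms on the right of \eqref{carl}, and let $\norm G_2=\sum_{l\leq2}\norm{h^l\nabla_x^lG}$. Define
\[
p=\abs{\nabla\psi}_g^2-\psi,\qquad Y=2h\pair{\nabla\psi,\nabla\,\cdot\,}_g+h\Delta_g\psi.
\]
The operator $Y$ is skew-symmetric. A direct computation gives
\[
Q:=Eh\d_{\bar w}E^{-1}=h\d_{\bar w}+\alpha(w-1),\qquad Q^*=-h\d_w+\alpha(\bar w-1),
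\]
\[
E(h\d_a-h^2\Delta_g)E^{-1}=Q-Q^*+Z,\qquad Z=-h^2\Delta_g+\frac Yw-\frac p{w^2}+2\alpha(\bar w-1).
\]
Since $[Q,Q^*]=2\alpha h$ and $\norm{QG}\leq\mathcal R$,
\begin{equation}\label{c1}
\norm{Q^*G}\leq\mathcal R+\sqrt{2\alpha h}\,\norm G,\qquad\norm{ZG}\leq C\big(\mathcal R+\sqrt h\,\norm G\big).
\end{equation}
The operator $Z$ differentiates only in $x$ and has leading part $-h^2\Delta_g$, so $\norm G_2\leq C(\norm{ZG}+\norm G)$. The commutator $[Z,Z^*]$ is $h$ times an operator of order two in $h\nabla_x$, so $\norm{Z^*G}^2\leq\norm{ZG}^2+Ch\norm G_2^2$. Therefore
\begin{equation}\label{c2}
\norm G_2\leq C(\mathcal R+\norm G),\qquad\norm{Z^*G}\leq C\big(\mathcal R+\sqrt h\,\norm G\big).
\end{equation}

Positivity comes from the mixed commutator
\[
[Z,Q^*]=h\Big(\frac{2p}{w^3}-\frac Y{w^2}\Big).
\]
For small $\eps$ we have $\re(2p/w^3)\geq p(x_0)>0$ and $\abs{\im w^{-2}}\leq C\eps$ on the support of $G$. As $Y$ is skew-symmetric,
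\[
p(x_0)h\norm G^2-C\eps h\norm G_2^2\leq\re([Z,Q^*]G,G)=\re\big((Q^*G,Z^*G)-(ZG,QG)\big).
\]
By \eqref{c1} and \eqref{c2},
\[
p(x_0)h\norm G^2\leq C(\eps+\sqrt\alpha)h\norm G^2+C\sqrt h\,\norm G\,\mathcal R+C\mathcal R^2.
\]
Fixing $\eps$ and $\alpha$ small, we obtain $\sqrt h\norm G\leq C\mathcal R$. Then \eqref{c2} gives $\sqrt h\norm G_2\leq C\mathcal R$, which implies \eqref{carl}.
\end{proof}

For a function $v(z,x)$ we write $v_h(w,x)=v(hw,x)$, and we put $\Omega=\{\abs{w-1}<1/2\}$.

\begin{lemma}\label{Llip}
Let $X$ be a connected Riemannian manifold without boundary, and let $0<\beta_1\leq\beta$. Let $v$ be admissible with values in $L^2(X)$, with $\nabla_zv,\nabla_x^2v\in L^2_{loc}$. Suppose that
\[
(\d_y-\Delta_g+\tilde L)v=f,\qquad\norm{e^{\beta_1/(hw)}f_h}_{L^2(\Omega\times X)}=O(1)\quad\text{as }h\to0,
\]
where $\tilde L$ is a first order operator in $x$ with bounded coefficients. Let $k(x)$ be the minimum of $\beta_1$ and the local rate of $v$ at $x$. Then $2\sqrt k$ is $1$-Lipschitz for the intrinsic distance of $X$.
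\end{lemma}

\begin{proof}
\emph{Step 1.} If $x\in X$ and $\kappa<k(x)$, then $x$ has a neighbourhood $O$ such that
\begin{equation}\label{local}
\big\|e^{\kappa/(hw)}(\abs{v_h}+\abs{\nabla_xv_h})\big\|_{L^2(\{\abs{w-1}<1/4\}\times O)}=O(1).
\end{equation}
Indeed, Lemma \ref{Lcomplex}(b) bounds $G=e^{\kappa/(hw)}v_h$ near $x$, for $w\in\Omega$, by a power of $1/h$. This function solves
\[
\Big(\d_a-h\Delta_g+h\tilde L+\frac\kappa{hw^2}\Big)G=he^{\kappa/(hw)}f_h.
\]
Multiplying by $\overline G$ times the square of a cutoff and integrating, we bound $\nabla_xG$ by a power of $1/h$ as well. The powers disappear on decreasing $\kappa$ slightly.

\emph{Step 2.} We claim that if $\psi$ is smooth, $\psi\leq k$ near $x_0$ and $\psi(x_0)=k(x_0)$, then
\begin{equation}\label{visc}
\abs{\nabla\psi(x_0)}_g^2\leq\psi(x_0).
\end{equation}
Suppose not. Then $\nabla\psi(x_0)\neq0$, and since $\psi\leq\beta_1$ we must have $k(x_0)<\beta_1$. Subtracting $d(x,x_0)^2$ from $\psi$, we may assume that $\psi<k$ away from $x_0$. Let $\chi(w,x)$ be a cutoff equal to $1$ near $(1,x_0)$. Take its support so small that Lemma \ref{Lcarl} applies and that $\abs{w-1}<1/4$ and $\psi<\beta_1$ on it.

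At each point $(w,x)$ of $\supp d\chi$, either $x\neq x_0$ or $w\neq1$. So there is $\kappa<k(x)$ with
\[
(\psi(x)-\kappa)\re(1/w)-\alpha\abs{w-1}^2<0.
\]
By \eqref{local} and compactness, $Ev_h$ and $E\nabla_xv_h$ are $O(e^{-c/h})$ in $L^2(\supp d\chi)$ for some $c>0$. The functions $\chi Ef_h$ and $\chi E\d_{\bar w}v_h$ are exponentially small too, because $\psi<\beta_1\leq\beta$ on $\supp\chi$. Apply \eqref{carl} to $F=\chi v_h$. The term $h^2\tilde LF$ contributes at most $Ch(\norm{EF}+\norm{Eh\nabla_xF})$ and is absorbed. Thus $\norm{E\chi v_h}=O(e^{-c/h})$, with a new $c>0$.

Now $h\log\abs E$ is continuous, independent of $h$, and equal to $k(x_0)$ at $(1,x_0)$. So on a small neighbourhood $\Omega'\times O'$ of this point, and for some $c'>0$,
\[
\norm{v_h}_{L^2(\Omega'\times O')}+\sup_{w\in\Omega'}\norm{\d_{\bar w}v_h(w)}_{L^2(O')}\leq Ce^{-(k(x_0)+c')/h}.
\]
For the second term we used admissibility and $k(x_0)<\beta$. By the Cauchy--Pompeiu formula, the left side controls $\norm{v_h(1)}_{L^2(O')}=\norm{v(h)}_{L^2(O')}$. Hence the local rate at $x_0$ exceeds $k(x_0)$. Since $k(x_0)<\beta_1$, this contradicts the definition of $k$.

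\emph{Step 3.} For $\eta>0$ let $S=2\sqrt{k+\eta}$, a bounded lower semicontinuous function. If a smooth function $S_0$ touches $S$ from below at a point, then \eqref{visc}, applied to $\psi=S_0^2/4-\eta$, gives $\abs{\nabla S_0}_g<1$ there.

Fix $x_1\in X$ and $r>0$ with $2r$ below the injectivity radius at $x_1$. Choose a smooth $\zeta$ with $\zeta'\geq1$, $\zeta(s)=s$ for $s\leq r$, and $\zeta(2r)>\sup S$. The function $S+\zeta(d(\cdot,x_1))$ attains its minimum over $\overline{B(x_1,2r)}$ at an interior point. That point is $x_1$, since otherwise a constant minus $\zeta(d(\cdot,x_1))$ would touch $S$ from below with gradient of length at least $1$. Thus $S(x_1)\leq S(x)+d(x,x_1)$ on $B(x_1,r)$. As $r$ can be chosen locally uniformly, $S$ is locally $1$-Lipschitz, and hence $1$-Lipschitz. It remains to let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
Write $\kappa(x)=\kappa_u(t_0,x)$, and let $\rho(x)$ be the right side of \eqref{formula}. We may assume that $\norm{u(t_0)}_{L^2}=1$.

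\emph{The lower bound.} We use the Davies--Gaffney argument \cite{Da} on the real axis $z=y$. As $\rho$ is $1$-Lipschitz, \eqref{heat} gives, for $\lambda\geq1$,
\begin{align*}
\frac d{dy}\norm{e^{\lambda\rho}\tilde u}^2&\leq-2\norm{e^{\lambda\rho}\nabla\tilde u}^2+(4\lambda+C)\norm{e^{\lambda\rho}\nabla\tilde u}\norm{e^{\lambda\rho}\tilde u}+C\norm{e^{\lambda\rho}\tilde u}^2\\
&\leq2(\lambda^2+C'\lambda)\norm{e^{\lambda\rho}\tilde u}^2.
\end{align*}
Since $\rho=0$ on $\supp u(t_0)$, we get $\norm{e^{\lambda\rho}\tilde u(y)}\leq e^{(\lambda^2+C'\lambda)y}$. Let $0<r<\rho(x)$ and take $\lambda=r/(2y)$. Then $\tilde u(y)=O(e^{-r^2/4y})$ in $L^2$ near $x$, which is the claim for interior $x$.

For $x\in\d\M$, take a smooth $0\leq\chi\leq1$ supported in $\{\rho>r\}$ and equal to $1$ near $x$. The function $v=e^{\lambda r\chi}\tilde u$ solves a Dirichlet heat equation with first order coefficients $O(\lambda)$ and potential $O(\lambda^2)$. On an interval of length $\lambda^{-2}$, the proof of \eqref{smoothing} applies to it with constants independent of $\lambda$. For small $y$ we have $\lambda^{-2}<y$, and therefore
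\[
\norm{v(y)}_{H^{7/4}}\leq C\lambda^{7/4}\norm{v(y-\lambda^{-2})}_{L^2}\leq C\lambda^{7/4}e^{r^2/4y}.
\]
So $\d_\nu\tilde u(y)=O(y^{-7/4}e^{-r^2/4y})$ in $L^2$ near $x$. In both cases $2\sqrt{\kappa(x)}\geq\rho(x)$.

\emph{The upper bound in the interior.} Lemma \ref{Llip}, with $X=\M^\circ$, $f=0$ and $\beta_1=\beta$, shows that $2\sqrt\kappa$ is $1$-Lipschitz on $\M^\circ$. If $\kappa(x)>0$, then $u(t_0)=\lim_{y\to0}\tilde u(y)$ vanishes near $x$. Thus $\kappa=0$ on $\M^\circ\cap\supp u(t_0)$, which is dense in $\supp u(t_0)$. Hence $2\sqrt\kappa\leq\rho$ on $\M^\circ$.

\emph{The upper bound on the boundary.} Let $x\in\d\M$ and $0<\beta_1<\kappa(x)$. Embed $\M$ in a closed Riemannian manifold $\widehat\M$ of the same dimension. Choose a connected neighbourhood $O$ of $x$ in $\widehat\M$ such that $F=1_O\d_\nu\tilde u$ has rate greater than $\beta_1$. Extend $\tilde u$ and the coefficients of $\tilde L$ by zero, and put
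\[
X=\M^\circ\cup O,\qquad v_0=(1-\Delta_g)^{-1}(F\,d\sigma_g),\qquad v=\tilde u-v_0,
\]
where the inverse is taken on $\widehat\M$. The map $F\mapsto v_0$ is bounded from $L^2(\d\M)$ to $H^1(\widehat\M)$. On $X$, the zero extension satisfies $(\d_y-\Delta_g+\tilde L)\tilde u=F\,d\sigma_g$. Hence
\[
(\d_y-\Delta_g+\tilde L)v=f:=(1-\d_y-\tilde L)v_0,\qquad\norm{f(z)}\leq C\big(\norm{F(z)}+\norm{\d_yF(z)}\big).
\]

By Lemma \ref{Lcomplex}(b) and admissibility, $e^{\beta_1/(hw)}F_h$ and its $\bar w$-derivative are exponentially small on $\{\abs{w-1}<3/4\}$. By the interior $L^2$ estimate for $\d_{\bar w}$, its full $w$-gradient is exponentially small in $L^2(\Omega)$. So $f$ satisfies the hypothesis of Lemma \ref{Llip}. The same interior estimate gives $\nabla_zv\in L^2_{loc}$, and the equation then gives $\nabla_x^2v\in L^2_{loc}$.

Since $\rate v_0>\beta_1$, the function $k$ of Lemma \ref{Llip} equals $\beta_1$ on $O\setminus\M$ and vanishes on $\M^\circ\cap\supp u(t_0)$. As $2\sqrt k$ is $1$-Lipschitz on $X$, we find $2\sqrt{\beta_1}=2\sqrt{k(x)}\leq d(x,\supp u(t_0))$. Letting $\beta_1\to\kappa(x)$ completes the proof.
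\end{proof}

\section{Unique Determination of the Manifold and the Potentials}\label{s5}
We first deduce approximate controllability. The unique continuation behind it is essentially contained in \cite{FLL}.

\begin{lemma}\label{Ldense}
The states $u^f(T)$, $f\in C_0^\infty((0,T)\times\Gamma)$, are dense in $L^2(\M)$.
\end{lemma}

\begin{proof}
By \eqref{N}, we must show that a Dirichlet solution with $\mathcal Nu=0$ vanishes. By \eqref{jump} and Lemma \ref{Lcomplex}(a), $\kappa_u=\beta$ on $(0,T)\times\Gamma$. By Proposition \ref{P}, $u$ vanishes at all times within distance $r_0$ of $\Gamma$. If $u=0$ on $(0,T)\times O$ with $O\subset\M^\circ$ open, then Lemma \ref{Lcomplex}(a) applies to $\tilde u|_O$, so $u$ also vanishes within distance $r_0$ of $O$. Finitely many such steps cover $\M$.
\end{proof}

In Theorem \ref{T1}, we saw in the introduction that (iii) implies (i), and (i) implies (ii) by \eqref{flux}. Assume (ii), and take the same $R$ for both systems. By Lemma \ref{Ldense}, the map $u_2^f(T)\mapsto u_1^f(T)$ extends to a unitary operator $W(T)$. Set
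\[
W(t)=U_1(t,T)W(T)U_2(T,t).
\]
If $u_2$ is a Dirichlet solution of the second system, then $u_1(t)=W(t)u_2(t)$ is one of the first. By \eqref{N},
\begin{equation}\label{sameN}
\mathcal N_1u_1=\mathcal N_2u_2.
\end{equation}
In this section, $u_1,u_2$ always denotes such a pair.

We shall show that $W$ carries distance functions to distance functions. Reading off the geometry from these multiplication operators is an idea of the boundary control method; see \cite{BD}. For bounded Borel functions $F_j$ on $\M_j$, write
\[
F_1\sim F_2\quad\text{if}\quad F_1W(t)=W(t)F_2\ \text{ for all }t\in(0,T).
\]
This relation is preserved by linear combinations, products, conjugation and bounded pointwise limits. It is therefore preserved by applying a bounded Borel function to finitely many related pairs. It also implies $\norm{F_1}_{L^\infty}=\norm{F_2}_{L^\infty}$.

Let $\rho_x=\min(r_0,d(x,\cdot))$. We call $x_1\in\M_1$ and $x_2\in\M_2$ \emph{matched} if $\rho_{x_1}\sim\rho_{x_2}$. Since $\norm{\rho_x-\rho_{x'}}_{L^\infty}=\min(r_0,d(x,x'))$, a point has at most one match, and limits of matched pairs are matched. Moreover,
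\begin{equation}\label{criterion}
\kappa_{u_1}(t,x_1)=\kappa_{u_2}(t,x_2)\ \text{ for all }t\text{ and }u_2\quad\Longrightarrow\quad x_1,x_2\text{ are matched}.
\end{equation}
Indeed, let $0<r\leq r_0$. Under this hypothesis, Proposition \ref{P} shows that $\varphi\in L^2(\M_2)$ vanishes on $B(x_2,r)$ if and only if $W(t)\varphi$ vanishes on $B(x_1,r)$. As $W(t)$ is unitary, $1_{B(x_1,r)}\sim1_{B(x_2,r)}$. Integrating in $r$ gives \eqref{criterion}.

Call a diffeomorphism $\Psi:O_1\to O_2$ between open sets $O_j\subset\M_j^\circ$ \emph{compatible} if $1_{O_1}\Psi^*F\sim1_{O_2}F$ for every bounded Borel function $F$ on $O_2$.

\begin{lemma}\label{Lcomp}
A compatible $\Psi$ is a Riemannian isometry. There is a function $m$ satisfying \eqref{gauge} on $(0,T)\times O_1$ such that $W(t)\varphi=m(t)\Psi^*\varphi$ on $O_1$ for all $\varphi\in L^2(\M_2)$. Every $x\in O_1$ is matched with $\Psi(x)$.
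\end{lemma}

\begin{proof}
Use $\Psi$ to identify $O_1$ and $O_2$ with one set $O$. Then $W(t)$ maps $L^2(O,dV_{g_2})$ unitarily onto $L^2(O,dV_{g_1})$ and commutes with all multiplications. So it is multiplication by a function $m(t)$ with $\abs m^2dV_{g_1}=dV_{g_2}$, and $m$ is continuous in $t$ with values in $L^2_{loc}$. Since $1_{O_1}W=W1_{O_2}$, the stated formula holds for all $\varphi$.

For $\varphi,\eta\in C_0^\infty(O)$, differentiate $(W(t)\varphi,\eta)=(W(T)U_2(T,t)\varphi,U_1(T,t)\eta)$ in $t$. This gives
\[
i(\d_tm)\varphi=H_1(m\varphi)-mH_2\varphi
\]
in the sense of distributions; the right side is meaningful because $A_1$ is Lipschitz. The difference of the two sides is a differential operator applied to $\varphi$, with distributional coefficients. Testing on functions that are locally polynomials shows that each coefficient vanishes.

The second order coefficients give $g_1=g_2$, whence $\abs m=1$. The first order coefficients then give $dm=i(A_2-A_1)m$. Thus $m(t)\in W^{2,\infty}_{loc}$ and $\Delta_{g_1,A_1}(m\varphi)=m\Delta_{g_2,A_2}\varphi$. What remains is $\d_tm=i(q_1-q_2)m$.

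It follows that $m(t)=m(t_0)e^{i\Theta(t)}$, where $\Theta(t)=\int_{t_0}^t(q_1-q_2)\,ds$. Lemma \ref{Lext} applies to $\Theta$ in $L^\infty(O)$, with the same $R$. The function $\tilde m=m(t_0)e^{i\tilde\Theta}$ and its reciprocal are bounded. The function $(\tilde u_1-\tilde m\tilde u_2)|_O$ is admissible, continuous up to $y=0$ and zero there. By Lemma \ref{Lcomplex}(a) its rate is $\beta$. Hence $\kappa_{u_1}=\kappa_{u_2}$ on $(0,T)\times O$, and \eqref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mathcal X$ be the union of the graphs of all compatible maps. By Lemma \ref{Lcomp}, it consists of matched pairs.

\emph{Step 1: $\mathcal X$ is nonempty.} By \eqref{sameN} and \eqref{jump}, Lemma \ref{Lcomplex}(a) applies to $\d_\nu\tilde u_1\,d\sigma_{g_1}-\d_\nu\tilde u_2\,d\sigma_{g_2}$ on relatively compact open subsets of $\Gamma$. By \eqref{criterion}, each point of $\Gamma$ is matched with itself. For nonempty $S\subset\Gamma$ let $\rho_S^j=\min(r_0,d(S,\cdot))$ on $\M_j$. Taking the infimum over a countable dense subset of $S$ gives $\rho_S^1\sim\rho_S^2$.

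Fix a nonempty open set $\Gamma_0\Subset\Gamma$. For small $\eps\in(0,r_0)$, each point of $\M_j$ within distance $\eps$ of $\Gamma_0$ has a unique nearest boundary point, and that point lies in $\Gamma$. So for compact $S\subset\Gamma_0$ and $0<s\leq\eps$ we have, in boundary normal coordinates,
\[
\{\rho_S^j=\rho_\Gamma^j<s\}=S\times[0,s).
\]
These sets generate the Borel subsets of $\Gamma_0\times[0,\eps)$. Hence the map that is the identity in boundary normal coordinates on $\Gamma_0\times(0,\eps)$ is compatible.

\emph{Step 2: extension to balls.} Fix $r_*\in(0,r_0)$ below the injectivity radii of closed extensions of $\M_1$ and $\M_2$. Let $x_2=\Psi(x_1)$ with $\Psi$ compatible, and put
\[
J=d\Psi(x_1),\qquad d_j=d(x_j,\d\M_j),\qquad r=\min(r_*,d_1,d_2),\qquad B_j=B(x_j,r).
\]
Let $\xi_1\in T_{x_1}\M_1$ and $\xi_2=J\xi_1$. By Lemma \ref{Lcomp}, the points $x_j(s)=\exp_{x_j}(s\xi_j)$ are matched for small $s$. As $s\to0$,
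\[
1_{B_j}\frac{\rho_{x_j}^2-\rho_{x_j(s)}^2}{2s}\longrightarrow1_{B_j}\big\langle\xi_j,\exp_{x_j}^{-1}(\cdot)\big\rangle_{g_j}
\]
pointwise and boundedly. So the normal coordinates on $B_1$ and $B_2$ are related by $\sim$, and so are $1_{B_1}$ and $1_{B_2}$. Therefore $\exp_{x_2}\circ J\circ\exp_{x_1}^{-1}:B_1\to B_2$ is compatible.

\emph{Step 3: $\min(r_*,d_1)=\min(r_*,d_2)$.} If not, we may suppose by symmetry that $r=d_1<\min(r_*,d_2)$. Let $p_1=\exp_{x_1}(r\xi)$, $\abs\xi=1$, be a boundary point nearest to $x_1$. By Step 2 and a passage to the limit, it is matched with $p_2=\exp_{x_2}(rJ\xi)$. Hence $1_{E_1}\sim1_{E_2}$ for the open sets
\[
E_j=\{\rho_{p_j}<\eps,\ \rho_{x_j}>r+\eps/2\}.
\]
For small $\eps$, the set $E_2$ contains $\exp_{x_2}((r+3\eps/4)J\xi)$, so it has positive measure.

On the other hand, $x'=\exp_{x_1}((r-\eps)\xi)$ lies on the inner normal geodesic from $p_1$, at depth $\eps$. Comparing with a half-space in boundary normal coordinates, every $x\in B(p_1,\eps)$ satisfies $d(x',x)\leq\sqrt2\,\eps+O(\eps^2)$. Thus
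\[
d(x_1,x)\leq r+(\sqrt2-1)\eps+O(\eps^2)<r+\eps/2.
\]
So $E_1$ is empty, a contradiction.

\emph{Step 4: conclusion.} By Steps 2 and 3, if the projection of $\mathcal X$ to $\M_j^\circ$ contains $x$, then it contains the ball of radius $\min(r_*,d(x,\d\M_j))$ about $x$. This projection is therefore open, closed and nonempty, so it is all of $\M_j^\circ$. As matches are unique, $\mathcal X$ is the graph of a bijection $\Psi:\M_1^\circ\to\M_2^\circ$. By Lemma \ref{Lcomp} it is a Riemannian isometry.

It extends to a distance preserving bijection $\M_1\to\M_2$. The extension is smooth: its restriction to the boundary preserves lengths, hence is smooth by the Myers--Steenrod theorem, and it preserves normal geodesics. It fixes $\Gamma$, because each $p\in\Gamma$ is matched with both $p$ and $\Psi(p)$.

The local functions $m$ of Lemma \ref{Lcomp} agree on overlaps. So $W(t)=m(t)\Psi^*$ and \eqref{gauge} holds on $(0,T)\times\M_1$. These equations give the required regularity of $m$ up to the boundary. If $u_2$ is strong, then so is $u_1=m\Psi^*u_2$, and \eqref{sameN} yields $(m(t)-1)\d_\nu u_2(t)=0$ on $\Gamma$. For fixed $t$, the function $u_2(t)\in\mathcal D$ is arbitrary. Hence $m=1$ on $(0,T)\times\Gamma$, which proves (iii).
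\end{proof}

\section{Stable Determination of the Potentials}\label{s6}
Here $(\M,g)$ is simple and no Gevrey condition is assumed. We use the geometric optics solutions of \cite[Section 3]{KT}. The gain comes from keeping every error proportional to the difference of the potentials. An almost Lipschitz estimate of this kind was obtained by Bao and Yun \cite{BY} for time-independent potentials in the wave equation.

Fix a slightly larger simple manifold $\M_e$ containing $\M$ in its interior. Let $I_0$ and $I_1$ be the geodesic ray transforms on $\M_e$ of functions and $1$-forms on $\M$, extended by zero. By \cite[Sections 7 and 8, Theorems 3 and 4]{SU}, the normal operator $I_l^*I_l$ is pseudodifferential of order $-1$, and
\[
\norm f_{L^2(\M)}\leq C\norm{I_l^*I_lf}_{H^1(\M_e)}
\]
for functions ($l=0$) and for $1$-forms with $\delta f=0$ in $\M$ ($l=1$). The zero extension of a Lipschitz $f$ lies in $H^{1/4}$, so $\norm{I_l^*I_lf}_{H^{5/4}}\leq C\norm f_{W^{1,\infty}(\M)}$. Interpolate $H^1$ between $L^2$ and $H^{5/4}$, and use $\norm f_{L^\infty}\leq C\norm f_{L^2}^{2/(n+2)}\norm f_{W^{1,\infty}}^{n/(n+2)}$. For such $f$ this gives
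\begin{equation}\label{ray}
\norm f_{L^\infty(\M)}\leq C\norm{I_lf}_{L^\infty}^{c_0}\norm f_{W^{1,\infty}(\M)}^{1-c_0},\qquad c_0=\frac2{5(n+2)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
By $L^p$ elliptic regularity, $\d_t^l\phi$ is bounded in $L^\infty(0,T;W^{k+2-l,p})$ for $0\leq l\leq k+1$ and $n<p<\infty$. Hence $d\phi$ and $\d_t\phi$ are bounded in $W^{k,\infty}$. Replace $(A_1,q_1)$ by the gauge equivalent pair $(A_1-d\phi,q_1+\d_t\phi)$. All four potentials are then bounded in $W^{k,\infty}$, and $A=A_1-A_2$ satisfies $\delta A=0$. Put $q=q_1-q_2$ and
\[
\mathcal E=\norm A_{L^\infty}+\norm q_{L^\infty},\qquad D=\norm A_{W^{1,\infty}}+\norm q_{W^{1,\infty}}.
\]
Let $\gamma$ be any positive upper bound for $\norm{\Lambda_{A_1,q_1}-\Lambda_{A_2,q_2}}$. We shall prove that
\begin{equation}\label{hom}
\mathcal E\leq C\gamma^\vartheta D^{1-\vartheta}
\end{equation}
for some $\vartheta\in(0,1)$ depending only on $n$. Since $D\leq C\mathcal E^{1-1/k}$ by interpolation, this gives \eqref{stab} with $c_n=(1-\vartheta)/\vartheta$. As \eqref{hom} is trivial for $\gamma\geq D$, we assume that $s=\gamma/D<1$.

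\emph{Geometric optics.} Extend the potentials to $\M_e$ by one linear extension operator, bounded on $W^{l,\infty}$ for $0\leq l\leq5$. Take polar normal coordinates $(r,\theta)$ centred at a point of $\d\M_e$, with $dV_g=\mu^{1/2}dr\,d\theta$. All constants will be uniform in the centre. Let $P_j=i\d_t-H_j$ and $\Phi=\lambda r-\lambda^2t$, with $\lambda\geq1$. Then
\[
e^{-i\Phi}P_je^{i\Phi}=2i\lambda\mathcal T_j+P_j,\qquad\mathcal T_j=\d_r+iA_j(\d_r)+\frac{\d_r\mu}{4\mu}.
\]
Let $\eta(t,\theta)$ be real, smooth and compactly supported in $0<t<T$, and write $\norm\eta_5=\norm\eta_{W^{5,\infty}}$. Put
\[
a_j=\eta\,\mu^{-1/4}\exp\Big(-i\int_0^rA_j(\d_r)\,dr'\Big),
\]
so that $\mathcal T_ja_j=0$. Solve $2i\mathcal T_jb_j=-P_ja_j$ with $b_j=0$ at a fixed small positive value of $r$. On $(0,T)\times\M$ we have $\norm{a_j}_{W^{5,\infty}}+\norm{b_j}_{W^{3,\infty}}\leq C\norm\eta_5$.

Next solve $P_jR_j=-\lambda^{-1}e^{i\Phi}P_jb_j$ with zero Dirichlet data and $R_1(0)=R_2(T)=0$. By \eqref{fwd} and interpolation,
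\[
\lambda\norm{R_j}_{L^2}+\norm{\nabla_xR_j}_{L^2}\leq C\norm\eta_5.
\]
The functions $u_j=e^{i\Phi}(a_j+b_j/\lambda)+R_j$ solve $P_ju_j=0$, with $u_1(0)=u_2(T)=0$. Their boundary values $f_j$ satisfy $\norm{f_1}_{H^{9/4,3/2}}\leq C\lambda^6\norm\eta_5$ and $\norm{f_2}_{L^2}\leq C\norm\eta_5$.

Subtracting the weak formulations of the two equations gives
\begin{multline*}
\int_0^T\!\!\int_{\d\M}\overline{f_2}\,(\Lambda_{A_1,q_1}-\Lambda_{A_2,q_2})f_1\,d\sigma_g\,dt\\
=\int_0^T\!\!\int_\M\Big(i\pair{A,u_1d\overline{u_2}-\overline{u_2}du_1}_g+\big(\abs{A_1}_g^2-\abs{A_2}_g^2-q\big)u_1\overline{u_2}\Big)dV_g\,dt.
\end{multline*}
This identity needs no condition on $A$ at the boundary. Inserting the solutions, we obtain
\begin{equation}\label{main}
\Big|\int_0^T\!\!\int_\M\big(2\lambda A(\d_r)-q\big)a_1\overline{a_2}\,dV_g\,dt\Big|\leq C\norm\eta_5^2\big(\gamma\lambda^6+\norm A_{L^\infty}+D/\lambda\big).
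\end{equation}
Here $a_1\overline{a_2}\,dV_g=\eta^2e^{-i\omega}dr\,d\theta$, where $\omega=\int_0^r(A_1-A_2)(\d_r)\,dr'$ and $\abs\omega\leq C\norm A_{L^\infty}$.

\emph{The magnetic potential.} The geodesic with direction $\theta$ meets $\M$ in a possibly empty interval $[r_-,r_+]$. Define
\[
F(t,\theta)=\int_{r_-}^{r_+}A(\d_r)e^{-i\omega}dr,\qquad\text{so that}\qquad\abs F=\abs{e^{iI_1A}-1}.
\]
By strict convexity of $\d\M$, the intervals for two directions $\theta,\theta'$ differ by a set of length at most $C\abs{\theta-\theta'}^{1/2}$. Hence $F$ and $I_0q$ are $\frac12$-H\"older in $(t,\theta)$, with constant $CD$. Dividing \eqref{main} by $\lambda$ and taking $\lambda=s^{-1/6}$, we find
\[
\Big|\iint F\eta^2\,d\theta\,dt\Big|\leq C\norm\eta_5^2(\gamma\lambda^5+D/\lambda)\leq C\norm\eta_5^2\,Ds^{1/6}.
\]
For $0<\eps\leq1$ we can choose $\eta$ supported within distance $\eps$ of any given point, with $\iint\eta^2=1$ and $\norm\eta_5^2\leq C\eps^{-n-10}$. Thus
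\begin{equation}\label{moll}
\sup\abs F\leq CD\inf_{0<\eps\leq1}\big(\eps^{1/2}+\eps^{-n-10}s^{1/6}\big)\leq CDs^{\frac1{6(2n+21)}}.
\end{equation}

We claim that $\sup\abs{I_1A}\leq C\sup\abs F$. This is clear if $\abs{I_1A}\leq\pi$ everywhere. Otherwise $\abs{I_1A}$ takes the value $\pi$, because it is continuous in $\theta$ and vanishes on geodesics that miss $\M$. Then $\sup\abs F=2$, while $I_1A$ is bounded a priori. This proves the claim. By \eqref{ray}, applied for each $t$,
\[
\norm A_{L^\infty}\leq CDs^{c_1},\qquad c_1=\frac{c_0}{6(2n+21)}.
\]

\emph{The electric potential.} Now take $\lambda=s^{-c_1/7}$ in \eqref{main}. Since $\abs{e^{-i\omega}-1}\leq C\norm A_{L^\infty}$,
\[
\Big|\iint(I_0q)\,\eta^2\,d\theta\,dt\Big|\leq C\norm\eta_5^2\big(\gamma\lambda^6+\lambda\norm A_{L^\infty}+D/\lambda\big)\leq C\norm\eta_5^2\,Ds^{c_1/7}.
\]
Arguing as in \eqref{moll} and using \eqref{ray}, we get $\norm q_{L^\infty}\leq CDs^\vartheta$ with $\vartheta=c_0c_1/(7(2n+21))$. As $\vartheta\leq c_1$, this proves \eqref{hom}.

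\emph{The upper bound for the exponent.} Take $A_1=A_2=0$, $q_2=0$ and $q_1=N^{-k}\chi(x)\cos(Nx^1)$. Here $\chi\neq0$ is real, smooth, supported in an interior chart, and small enough for \eqref{apriori} to hold for all $N\geq1$. Then $\norm{q_1}_{L^2}\geq cN^{-k}$ for large $N$.

Let $f\in H_0^{9/4,3/2}$ have norm $1$, so that $u_1^f$ is bounded in $H^{1,2}$. The function $v=u_1^f-u_2^f$ solves $(i\d_t+\Delta_g)v=-q_1u_1^f$ with zero initial and boundary data. By \eqref{fwd}, $\norm v_{L^2(0,T;H^2)}\leq CN^{-k}$. Writing $\cos(Nx^1)=N^{-1}\d_{x^1}\sin(Nx^1)$ shows that $q_1u_1^f$ is $O(N^{-k-1})$ in $L^2(0,T;H^{-1})$. The same holds for $v$, because the free Dirichlet propagator is bounded on $H^{-1}$. Interpolation gives
\[
\norm{\d_\nu v}_{L^2((0,T)\times\d\M)}\leq C\norm v_{L^2(0,T;H^{7/4})}\leq CN^{-k-\frac1{12}}.
\]
So $\norm{\Lambda_{0,q_1}-\Lambda_{0,0}}\leq CN^{-k-1/12}$. Letting $N\to\infty$ rules out every exponent greater than $k/(k+\frac1{12})$.
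\end{proof}

\end{document}
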